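\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}{Assumption}

\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\Id{{\mathbf 1}}
\newcommand\ve{\varepsilon}
\newcommand\Cov{\operatorname{Cov}}

\title[Heavy ball in an ideal gas]{Brownian motion of a heavy ball in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a ball colliding elastically with the atoms of an infinite ideal
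gas in equilibrium in $\bR^d$, $d\geq 3$, with all the physical parameters
kept fixed. We show that, at every density, a ball at least $10^6$ times
heavier than an atom satisfies the invariance principle with a positive
diffusion constant, even after conditioning on almost any past history.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The simplest mechanical model of Brownian motion is the Rayleigh gas: a
ball (the \emph{molecule}) is hit by point particles (the \emph{atoms})
which do not interact among themselves. Whether the molecule diffuses is
an old question (see \cite{ST2, Sp} for a general discussion). The
difficulty is memory. An atom may hit the molecule again after an
arbitrarily long time, and the past trajectory screens off part of the
incoming atoms. Most of the rigorous work removes this memory by a limit
on the parameters, either the limit of infinite mass ratio
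\cite{Ho, DGL, ST2} or the low density limit (see \cite{MST}, and
\cite{BGS, LT} for diffusive limits of this kind in related models).

For fixed parameters much less is available. On the line, the case of
equal masses is solved in \cite{Ha, Spi}, and diffusive bounds on the
variance for unequal masses are given in \cite{SS, ST1}. Ergodic
properties have been obtained after adding barriers to the system
\cite{GLR, ET}. Diffusion at fixed parameters is known for other models,
such as the periodic Lorentz gas \cite{BuS} and a quantum particle weakly
coupled to phonons \cite{DK}. To our knowledge, for the Rayleigh gas in
dimension $d\geq2$ neither the CLT nor the linear growth of the variance
has been proved for any fixed value of the parameters.

Here we prove both when $d\geq 3$ and the mass ratio is at least $10^6$.
The density, the temperature and the radius are arbitrary, and only space
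and time are rescaled. The convergence to Brownian motion holds
conditionally on almost every past of the molecule; we call this the
\emph{quenched} statement. The number $10^6$ is not optimized, but the
method does need a heavy molecule. Light molecules and the case $d=2$
remain open.

Our starting point is the work of Dolgopyat and Liverani \cite{DL} on
random walks in a deterministically evolving environment. They show that
two walks in the same environment become independent at a polynomial
rate, since they are correlated only through their rare close encounters,
and they conclude by Borel--Cantelli. (The use of two walks for quenched
limit theorems goes back to \cite{BoS}.) We apply this idea to a different
pair: \emph{the past and the future of the molecule are two trajectories
in the same gas}, and a close encounter is an atom whose line meets both.
For $d\geq 3$ encounters between distant times are rare. Those near time
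zero are not, and a single one changes the whole trajectory.

To get rid of them we use the very fast atoms. An atom which arrives and
leaves faster than the molecule ever moves can be neither screened nor met
again, so these atoms act as an exactly Markovian noise on the velocity.
(Treating atoms that cannot return as a noise is classical, cf.\
\cite{GLR}.) For a heavy molecule observed up to time $T$, the strength of
this noise is at least a very small negative power of $T$. This has two
consequences. First, the forward--backward martingale method of Lyons and
Zheng \cite{LZ} gives an almost diffusive moment bound. Second, without
changing the large scale statistics, we can insert between past and future
a long stretch during which the velocity is resampled so often that the
molecule hardly moves. Since a ball at rest is convex, this removes the
encounters near time zero.

Section \ref{sec:model} describes the model and derives the main result
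(Theorem \ref{thm:main}) from its annealed version (Proposition
\ref{prop:annealed}) and from the asymptotic independence of past and
future (Lemma \ref{lem:key}). Section \ref{sec:gas} collects the facts we
need about the gas. Proposition \ref{prop:annealed} is deduced from Lemma
\ref{lem:key} in Section \ref{sec:annealed}. Section \ref{sec:memory}
reduces Lemma \ref{lem:key} to a statement on two trajectories (Lemma
\ref{lem:two}), which is established in Section \ref{sec:two}.

\begin{conv}
The letters $C$ and $c$ stand for positive constants which depend only on
the dimension $d$, the density $\rho$ and the mass $M$, and which may
change from line to line. Any further dependence is shown by a subscript.
\end{conv}

\section{Model and Results}\label{sec:model}

We choose units in which the radius of the molecule, the mass of an atom
and the temperature are equal to one. The remaining parameters are the
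mass $M$ of the molecule and the density $\rho>0$ of the gas. An atom is a
point $a=(x,v)$ of
\[
X:=\{(x,v)\in\bR^d\times\bR^d\;:\;|x|>1\},
\]
where $x$ is its position relative to the center of the molecule and $v$
is its velocity. A state is a pair $z=(V,\omega)$, where $V\in\bR^d$ is
the velocity of the molecule and $\omega\subset X$ is the countable set of
atoms. The center of the molecule is $Q(t)$, with $Q(0)=0$, and its
velocity $V(t)$ is taken right continuous.

\begin{ass}[\em Dynamics]\label{ass:dyn}
All particles move freely, except when an atom touches the molecule. If
this happens at the point $Q+n$, $|n|=1$, the velocities $V,v$ become
\begin{equation}\label{eq:collision}
V'=V-\frac{2w}{M+1}\,n,\qquad v'=v+\frac{2Mw}{M+1}\,n,
\qquad w:=(V-v)\cdot n.
\end{equation}
\end{ass}

By a \emph{motion} on a compact time interval containing $0$ we mean a
solution with finitely many contacts, each involving a single atom and
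having $w>0$. By induction on the contacts, a state has at most one motion
on a given interval. Set $\gamma_M(V):=(M/2\pi)^{d/2}e^{-M|V|^2/2}$ and
$\lambda(dx\,dv):=\rho\,\gamma_1(v)\,dx\,dv$.

\begin{ass}[\em Equilibrium]\label{ass:eq}
Initially $V$ has density $\gamma_M$, and $\omega$ is an independent
Poisson process on $X$ with intensity $\lambda$.
\end{ass}

We write $\bP$ for this law of $z$ and $\bE$ for its expectation.

\begin{ass}[\em Dimension and mass]\label{ass:mass}
We have $d\geq 3$ and $M\geq 10^6$.
\end{ass}

These three assumptions are in force throughout.

\subsection{The gas as seen from the molecule}

Let $\Phi_tz$ be the state at time $t$, with the positions of the atoms
measured from $Q(t)$.

\begin{lemma}\label{lem:flow}
Almost every state has a motion on every time interval, and $\Phi_t$
preserves $\bP$. The law of the stationary process $V(\cdot)$ is invariant
under time reversal and under orthogonal maps. Moreover, for all $t,U>0$,
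\begin{gather}
\bP(\text{a collision occurs in }[0,t]\;|\;V(0))\leq Ct\,(1+|V(0)|),
\label{eq:first}\\
\bP\Big(\sup_{0\leq s\leq t}|V(s)|>U\Big)\leq C(1+t)\,e^{-MU^2/3},
\label{eq:speed}\\
\bP\big(|Q(s)|>U|s|\text{ for some }s\in\bR\big)\leq Ce^{-MU^2/3}.
\label{eq:cone}
\end{gather}
\end{lemma}

The existence of the dynamics is classical (cf.\ \cite{DGL}). For
completeness the whole lemma is proved in Section \ref{sec:flow}.

\subsection{Annealed statistical properties}

For $T>0$ define $Q^T\in\cC^0([0,1],\bR^d)$ by $Q^T(u):=T^{-1/2}Q(Tu)$.
Let $b_{d-1}$ be the volume of the unit ball of $\bR^{d-1}$.

\begin{prop}\label{prop:annealed}
The limit $\sigma^2:=\lim_{t\to\infty}\bE|Q(t)|^2/(td)$ exists, is finite,
and satisfies
\begin{equation}\label{eq:lower}
\sigma^2\geq\left(\rho\, b_{d-1}\iint |V-v|\,v_1^2\,
\gamma_M(V)\gamma_1(v)\,dV\,dv\right)^{-1}>0.
\end{equation}
Under $\bP$, as $T\to\infty$, $Q^T$ converges in law to the Brownian
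motion with covariance matrix $\sigma^2I$.
\end{prop}

The proof is given in Section \ref{sec:annealed}.

\subsection{Main result: Quenched invariance principle}

Let $\cP:=\sigma\{V(s):s\leq 0\}$ be the past of the molecule.

\begin{thm}\label{thm:main}
Suppose that Assumptions \ref{ass:dyn}, \ref{ass:eq} and \ref{ass:mass}
hold, and let $\rho>0$ be arbitrary. Then, almost surely, the conditional
law of $Q^T$ given $\cP$ converges weakly, as $T\to\infty$, to the law of
the Brownian motion with covariance matrix $\sigma^2I$. Here
$0<\sigma^2<\infty$ is as in Proposition \ref{prop:annealed}.
\end{thm}

\begin{proof}
A \emph{past functional} is a real measurable function of
$(V(s))_{-t\leq s\leq 0}$ for some finite $t$. A \emph{future functional
of horizon $T$} is a real measurable function of $(V(s))_{0\leq s\leq T}$.
For any bounded function $H$ of the state put
\[
\eta(H):=\sup_{0\leq s\leq 1}\bE|H\circ\Phi_s-H|.
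\]
We will use the following estimate, proved in Section \ref{sec:memory}.

\begin{lemma}\label{lem:key}
Let $T\geq 2$, let $G$ be a past functional and let $H$ be a future
functional of horizon $T$, with $|G|,|H|\leq1$. Then
\[
|\Cov(G,H)|\leq C\left(T^{-1/100}+T^{8/100}\,\eta(H)^{1/4}\right).
\]
\end{lemma}

Let $F$ be a bounded Lipschitz function on $\cC^0([0,1],\bR^d)$. Since
$Q(t)\circ\Phi_s=Q(t+s)-Q(s)$, estimate \eqref{eq:speed} gives
\[
\eta(F(Q^T))\leq C_F\,T^{-1/2}\,\bE\sup_{0\leq s\leq T+1}|V(s)|
\leq C_F\,T^{-1/2}\sqrt{\ln T}.
\]
The bound of Lemma \ref{lem:key} does not depend on the length of the past
seen by $G$. Taking the supremum over $G$ and using martingale convergence
we obtain
\[
\bE\left|\bE(F(Q^T)\,|\,\cP)-\bE F(Q^T)\right|\leq C_F\,T^{-1/100}.
\]
This is summable along $T_j:=j^{200}$. Let $F$ run through a countable
convergence determining family. By Borel--Cantelli and Proposition
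\ref{prop:annealed}, almost surely the conditional law of $Q^{T_j}$
converges to the required limit.

Finally, if $T_{j-1}<T\leq T_j$, then
$Q^T(u)=\alpha^{-1/2}Q^{T_j}(\alpha u)$ with $\alpha=T/T_j\to1$. This
transformation is jointly continuous in $\alpha$ and in the path, so the
convergence holds as $T\to\infty$ through all real values.
\end{proof}

\begin{rem}
In particular, the invariance principle holds for Lebesgue almost every
prescribed initial velocity of the molecule.
\end{rem}

\section{Proofs: Gas}\label{sec:gas}

\subsection{The equilibrium dynamics}\label{sec:flow}

\begin{proof}[\bfseries Proof of Lemma \ref{lem:flow}]
Fix $t>0$. Keep only the atoms with $x\in[-\ell/2,\ell/2)^d$ and impose
periodic boundary conditions. Given the number of atoms, this system is a
billiard in a compact domain with piecewise smooth boundary. For such a
billiard almost every orbit has finitely many reflections in finite time,
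none of them tangential or at a corner, and the flow preserves the energy
and the Liouville measure \cite[Chapter 6]{CFS}. Hence the periodic system
seen from the molecule is stationary, and each particle has a Maxwellian
velocity at each time.

By Jensen's and Markov's inequalities, the expected number of particles
(molecule included) which travel more than $\ell/10$ during $[-t,t]$ is at
most $C\ell^d(t/\ell)^{d+1}$. The expected number of discarded atoms with
$t|v|\geq|x|/2$ also tends to zero as $\ell\to\infty$. If there is no
particle of either kind, then the periodic motion, lifted to $\bR^d$ and
completed by the free motion of the discarded atoms, is a motion of $z$.
Moreover the two systems agree within distance $\ell/10$ of the molecule.
Letting $\ell\to\infty$ proves existence and invariance.

Orthogonal maps preserve $\bP$ and commute with $\Phi_t$. Reversing all
the velocities preserves $\bP$ and conjugates $\Phi_t$ to $\Phi_{-t}$.
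Composing it with the orthogonal map $-I$ gives the reversibility of
$V(\cdot)$.

Up to its first collision the molecule moves on a straight line. The atoms
which it would meet on this line before time $t$ form a set of
$\lambda$-measure $\rho\,b_{d-1}t\int|V-v|\gamma_1(v)\,dv$, which gives
\eqref{eq:first}.

Suppose that the speed exceeds $U$ somewhere in $[0,t]$, while
$|V(t)|\leq U$. Then, for all large $N$, there is $0\leq j<N$ such that
$|V(jt/N)|>U$ and a collision occurs in $(jt/N,(j+1)t/N]$. By
\eqref{eq:first}, stationarity and Fatou's lemma this has probability at
most $Ct\,\bE[(1+|V|)\Id_{\{|V|>U\}}]$, and \eqref{eq:speed} follows.

If $|Q(s)|>U|s|$, then by Jensen's inequality the time average of
$e^{M|V|^2/3}$ between $0$ and $s$ exceeds $e^{MU^2/3}$. Since
$\bE e^{M|V|^2/3}\leq C$, the maximal ergodic inequality gives
\eqref{eq:cone}.
\end{proof}

\subsection{The atoms met by a trajectory}\label{sec:met}

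Let $\hat\lambda:=\sum_{j\geq0}\lambda^{\otimes j}/j!$, regarded as a
measure on the finite subsets of $X$. The Mecke formula
\cite[Theorem 4.4]{LP} states that, for measurable $F\geq0$,
\begin{equation}\label{eq:mecke}
\bE\sum_{\chi\subset\omega\text{ finite}}F(\chi,\omega\setminus\chi)
=\int\bE F(\chi,\omega)\,\hat\lambda(d\chi).
\end{equation}
We will often use it with $\chi$ reduced to a single atom. It shows, in
particular, that for $\bP\otimes\lambda$ almost every $(z,a)$ the state
$z+a$, obtained by adding the atom $a$, has a motion on every interval.

Fix $V$ and an interval $[0,t]$. If $\omega$ admits a motion and
$a=(x,v)\in X$, set
\[
\theta_\omega(a):=\inf\{s\in[0,t]\;:\;|x+sv-Q(s)|\leq1\},\qquad
S(\omega):=\{a\in X\;:\;\theta_\omega(a)<\infty\}.
\]
Thus $\chi(\omega):=\omega\cap S(\omega)$ is the finite set of the atoms
that collide. Uniqueness of the motion has two consequences.
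\begin{enumerate}[(i)]
\item Adding or deleting atoms outside $S(\omega)$ gives a configuration
which admits a motion, with the same trajectory of the molecule.
\item If $\omega\cup\{a\}$ also admits a motion, then the two trajectories
agree up to time $\theta_\omega(a)$, and
$\theta_{\omega\cup\{a\}}(a)=\theta_\omega(a)$.
\end{enumerate}
In addition, bounding the volume swept by a moving ball,
\begin{equation}\label{eq:sweep}
\operatorname{Leb}\{x\;:\;(x,v)\in S(\omega)\}
\leq b_{d-1}\int_0^t|V(s)-v|\,ds.
\end{equation}

Let $\cK$ be the family of the finite configurations which admit a motion
in which all their atoms collide.

\begin{lemma}\label{lem:density}
For almost every $V$, the law of $\chi(\omega)$ is
$\Id_{\cK}(\chi)\,e^{-\lambda(S(\chi))}\,\hat\lambda(d\chi)$.
\end{lemma}

\begin{proof}
Let $\chi\subset\omega$ be finite. By (i), $\omega$ admits a motion with
$\chi(\omega)=\chi$ if and only if $\chi\in\cK$ and $\omega\setminus\chi$
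has no point in $S(\chi)$. Now apply \eqref{eq:mecke}.
\end{proof}

\begin{rem}\label{rem:reset}
We used only that the motion exists almost surely, that it is unique, and
that atoms move freely until they touch the molecule. Hence this
subsection applies also to backward motions, to a gas with a drift, and to
motions in which the velocity of the molecule is reset to prescribed
values at finitely many prescribed times.
\end{rem}

\subsection{Fast collisions}\label{sec:fast}

Given $T\geq 2$, we set from now on
\begin{equation}\label{eq:param}
U:=\sqrt{\frac{30\ln T}{M}},\qquad r:=\frac{4U}{M+1},\qquad
p:=T^{-9},\qquad \kappa:=4\cdot10^{-4}.
\end{equation}
The probabilities in \eqref{eq:speed}, for $t\leq T$, and in
\eqref{eq:cone} are then at most $Cp$. The assumption on the mass enters
through the inequality
\begin{equation}\label{eq:heavy}
e^{13U^2}=T^{390/M}\leq T^\kappa .
\end{equation}

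Let $B:=\{V:|V|\leq U\}$ and $\zeta:=\inf\{s\geq0:V(s)\notin B\}$. We call
a collision \emph{fast} if it occurs at a time $s\in(0,\zeta)$ and
$2U<w<4U$. The last condition means $r<|V(s)-V(s-)|<2r$, so the fast
collisions can be read from the path of $V$. By \eqref{eq:collision}, in a
fast collision
\begin{equation}\label{eq:normal}
-5U<v\cdot n=V\cdot n-w<-U,\qquad v'\cdot n=V'\cdot n+w>U.
\end{equation}

For $V,V'\in B$ with $r<|V-V'|<2r$, define $n$ and $w>0$ by the first
equation of \eqref{eq:collision}, and put
\[
k(V,V'):=\frac{\rho\,(M+1)^2}{4\sqrt{2\pi}}\,|V-V'|^{2-d}\,
e^{-(V\cdot n-w)^2/2}.
\]
Set $k:=0$ for all other pairs. Passing to polar coordinates, one sees
that $k(V,V')\,dV'$ is the image under $(n,v)\mapsto V'$ of the measure
\[
\pi_V(dn\,dv):=\rho\,w\,\Id_{\{2U<w<4U,\ V'\in B\}}\,\gamma_1(v)\,dn\,dv,
\qquad V\in B,
\]
where $dn$ is the surface measure. Conservation of energy and
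\eqref{eq:normal} give
\begin{equation}\label{eq:balance}
\gamma_M(V)k(V,V')=\gamma_M(V')k(V',V),\qquad \int k(V,V')\,dV'\leq C.
\end{equation}

\begin{lemma}\label{lem:fast}
Let $a_s\in\omega$ be the initial datum of the atom which collides at time
$s$, and let $z-a_s$ be the initial state with this atom deleted. For
measurable $F\geq0$,
\begin{equation}\label{eq:palm}
\bE\sum_{s\text{ fast}}F(s,z-a_s,a_s)
=\bE\int_0^\zeta\! ds\int\pi_{V(s)}(dn\,dv)\,
F\big(s,z,(Q(s)+n-sv,v)\big).
\end{equation}
In particular, in the natural filtration of $(V(s))_{s\geq0}$, the point
process of the pairs $(s,V(s))$ with $s$ fast has compensator
$\Id_{\{s<\zeta\}}k(V(s),V')\,dV'ds$.
\end{lemma}

\begin{proof}
Suppose that $|V|\leq U$ on $[0,s)$ and that $v\cdot n<-U$. Put
$x=Q(s)+n-sv$. For $0\leq u<s$,
\[
n\cdot(x+uv-Q(u))=1+n\cdot(Q(s)-Q(u))-(s-u)\,v\cdot n>1.
\]
Hence $(x,v)\in X$, and its line does not touch the molecule before time
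$s$. In particular a fast collision is the first collision of its atom.

By \eqref{eq:mecke} and (ii), the left side of \eqref{eq:palm} is
therefore $\bE\int F(\theta_\omega(a),z,a)\,\lambda(da)$, where the
integral runs over the atoms $a$ whose first contact with the trajectory
of $z$ would be a fast collision. By the previous paragraph, for fixed $v$
these atoms are parametrized, injectively and up to a null set, by
$(s,n)\mapsto x=Q(s)+n-sv$. The only constraints on $(s,n)$ are
$0<s<\zeta$, $2U<w<4U$ and $V'\in B$. The Jacobian of this map is
$(V(s)-v)\cdot n=w$, which proves \eqref{eq:palm}. The last statement
follows because $z$ and $z-a_s$ have the same trajectory before time $s$.
\end{proof}

Let $\cL f(V):=\int k(V,V')(f(V')-f(V))\,dV'$. By \eqref{eq:balance} this
is a bounded Markov generator on $B$, reversible with respect to
$\gamma_M$. Its Dirichlet form is
\[
\cE(f):=\frac12\iint\gamma_M(V)k(V,V')\,(f(V)-f(V'))^2\,dV\,dV'.
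\]

\begin{lemma}\label{lem:gap}
For each $f\in L^2(B)$,
\[
\iint_{B\times B}\gamma_M(V)\gamma_M(V')\,(f(V)-f(V'))^2\,dV\,dV'
\leq CT^\kappa\,\cE(f).
\]
\end{lemma}

\begin{proof}
We use a path argument. Let $N=\lceil5(M+1)\rceil$ and
$W_j=V+j(V'-V)/N$ for $0\leq j\leq N$. Then $W_j\in B$ and
$|W_{j+1}-W_j|\leq r/10$. The map $(V,V')\mapsto(W_j,W_{j+1})$ has
Jacobian $N^{-d}$. Since $|W_j|\leq\max\{|V|,|V'|\}$, we also have
$\gamma_M(V)\gamma_M(V')\leq C\gamma_M(W_j)$ for every $j$. By
Cauchy--Schwarz the left side of the lemma is thus at most
\[
C\iint_{\{W,W'\in B,\ |W-W'|\leq r/10\}}
\min\{\gamma_M(W),\gamma_M(W')\}\,(f(W)-f(W'))^2\,dW\,dW'.
\]
Let $W''$ lie in the ball of radius $r/10$ centered at
$W-\frac{3r}2\frac W{|W|}$. Since $U\geq2r$ we have $W''\in B$, and the
distances of $W''$ from $W$ and $W'$ belong to $(r,2r)$. Average the
inequality
\[
(f(W)-f(W'))^2\leq2(f(W)-f(W''))^2+2(f(W')-f(W''))^2
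\]
over $W''$, and integrate out $W'$ in the first term and $W$ in the
second. The volumes of the balls of radius $r/10$ cancel, and we obtain
the bound
\[
C\iint_{\{W,W''\in B,\ r<|W-W''|<2r\}}
\gamma_M(W)\,(f(W)-f(W''))^2\,dW\,dW''.
\]
On this domain, by \eqref{eq:normal} and \eqref{eq:heavy}, we have
$k\geq c\,U^{2-d}e^{-25U^2/2}\geq c\,e^{-13U^2}\geq c\,T^{-\kappa}$.
\end{proof}

\section{Annealed Invariance Principle}\label{sec:annealed}

We first prove an a priori bound, which does not rely on Lemma
\ref{lem:key}. In this section $e$ is the first coordinate vector.

\begin{lemma}\label{lem:moment}
For all $T\geq 2$ we have $\bE|Q(T)|^4\leq CT^{2+4\kappa}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the normalized restriction of $\gamma_M$ to $B$. By Lemma
\ref{lem:gap}, the operator $f\mapsto e^{s\cL}f-\nu(f)$ has norm at most
$\exp(-cT^{-\kappa}s)$ on $L^2(\nu)$. It has norm at most $2$ on
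$L^\infty(\nu)$, so by interpolation its norm on $L^4(\nu)$ is at most
$2\exp(-cT^{-\kappa}s/2)$. The function $f(V)=e\cdot V$ has zero average.
Hence $g:=\int_0^\infty e^{s\cL}f\,ds$ satisfies
\[
\cL g=-f,\qquad \|g\|_{L^4(\nu)}\leq CT^\kappa.
\]
By Lemma \ref{lem:fast},
\[
Z_t:=\sum_{s\leq t,\ s\text{ fast}}\big[g(V(s))-g(V(s-))\big]
+\int_0^{t\wedge\zeta}e\cdot V(s)\,ds
\]
is a martingale. Put $\Gamma_q(V):=\int k(V,V')|g(V')-g(V)|^q\,dV'$. By
\eqref{eq:balance}, $\Gamma_2^2\leq C\Gamma_4$ and
$\bE\Gamma_4(V)\leq CT^{4\kappa}$. The Burkholder--Davis--Gundy inequality
and stationarity yield\footnote{The process
$[Z]_t-\int_0^{t\wedge\zeta}\Gamma_2(V(s))\,ds$ is a martingale with
second moment $\bE\int_0^{t\wedge\zeta}\Gamma_4(V(s))\,ds$.}
\[
\bE Z_T^4\leq C\,\bE\Big(\int_0^T\Gamma_2(V(s))\,ds\Big)^2
+C\,\bE\int_0^T\Gamma_4(V(s))\,ds\leq CT^{2+4\kappa}.
\]

Let $Z_T^*$ be the same functional of the reversed path
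$s\mapsto V((T-s)-)$. By Lemma \ref{lem:flow} it has the law of $Z_T$. On
$\{\zeta>T\}$ the two paths have the same fast jumps, crossed in opposite
directions. The two sums then cancel, and
\[
Z_T+Z_T^*=2\,e\cdot Q(T).
\]
The complementary event contributes at most
$(\bE|Q(T)|^8)^{1/2}\,\bP(\zeta\leq T)^{1/2}\leq CT^4p^{1/2}\leq C$ to the
fourth moment. The lemma follows by isotropy.
\end{proof}

\begin{proof}[\bfseries Proof of Proposition \ref{prop:annealed}]
Let $t_1,t_2\geq0$ with $T:=t_1+t_2\geq2$, and consider the adjacent
increments
\[
A_1:=-T^{-1/2}\,e\cdot Q(-t_1),\qquad A_2:=T^{-1/2}\,e\cdot Q(t_2).
\]
Let $f_1,f_2$ be chosen among the functions $y$, $|y|$, $y^2$, with
degrees adding up to at most three. We claim that
\begin{equation}\label{eq:cov}
|\Cov(f_1(A_1),f_2(A_2))|\leq CT^{-\delta},\qquad\delta:=1/2000.
\end{equation}
Replace $A_1,A_2$ by their projections on the interval $[-b,b]$, where
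$b=T^{1/400}$. This changes the product $f_1(A_1)f_2(A_2)$ by at most
$2b^{-1}\max_i|A_i|^4$. The same is true for independent copies of $A_1$
and $A_2$. By Lemma \ref{lem:moment}, the covariance therefore changes by
at most $CT^{4\kappa}/b\leq CT^{-\delta}$. After division by
$b^{\deg f_i}$ the truncated variables are bounded by one, and the second
has $\eta\leq CT^{-1/2}$. By Lemma \ref{lem:key}, the covariance of the
truncated variables is at most $Cb^3T^{-1/100}\leq CT^{-\delta}$. This
proves \eqref{eq:cov}.

\emph{The variance.} Let $m_q(t):=\bE|e\cdot Q(t)|^q$. Since $\bE Q(t)=0$,
\eqref{eq:cov} gives
\[
|m_2(t_1+t_2)-m_2(t_1)-m_2(t_2)|\leq C(t_1+t_2)^{1-\delta}.
\]
Hence $m(t):=\lim_j2^{-j}m_2(2^jt)$ exists, and
$|m(t)-m_2(t)|\leq Ct^{1-\delta}$ for $t\geq1$. The function $m$ is
additive and nonnegative, so $m(t)=\sigma^2t$ for some finite
$\sigma\geq0$. By isotropy the covariance matrix of $Q(t)/\sqrt t$ tends
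to $\sigma^2I$.

\emph{Convergence.} Expanding $(|A_1|+|A_2|)^3$ and using \eqref{eq:cov}
together with $m_2(t)\leq Ct$, we get $m_3(2t)\leq2m_3(t)+Ct^{3/2}$ for
$t\geq1$. As $m_3(t)\leq Ct^3$, it follows that $m_3(t)\leq Ct^{3/2}$ for
all $t\geq 0$. By Kolmogorov's criterion the family $\{Q^T\}$ is tight,
and by uniform integrability every limit point is centered, with
covariance $\sigma^2uI$ at time $u$.

Fix $0\leq u_1<u_2\leq1$. After a time shift by $Tu_1$, Lemma
\ref{lem:key} applies to a bounded function of $(Q^T(u))_{u\leq u_1}$ and
a bounded Lipschitz function of $Q^T(u_2)-Q^T(u_1)$. It shows that their
covariance tends to zero. So every limit point has continuous paths and
independent increments, and it is the Brownian motion with covariance
$\sigma^2I$.

\emph{Positivity.} We use Galilean invariance, in the manner of the
Cram\'er--Rao inequality. Let $\tilde\bP$ be the law obtained by adding
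$e/\sqrt t$ to all the initial velocities. The law of $Q(t)/\sqrt t$ under
$\tilde\bP$ is that of $Q(t)/\sqrt t+e$ under $\bP$. Under $\tilde\bP$ the
gas has intensity $\exp(\psi)\lambda$, with $\psi(v)=v_1/\sqrt t-1/(2t)$.

The position $Q(t)$ is a function of the pair $(V,\chi(\omega))$ of
Section \ref{sec:met}. By Lemma \ref{lem:density}, the relative entropy of
the law of this pair under $\bP$ with respect to its law under $\tilde\bP$
equals
\[
\frac M{2t}+\bE\Big[\int_{S(\omega)}(\exp\psi-1)\,d\lambda
-\sum_{a\in\chi(\omega)}\psi(a)\Big]
=\frac M{2t}+\bE\int_{S(\omega)}(\exp\psi-1-\psi)\,d\lambda,
\]
where we used \eqref{eq:mecke} and (ii). By \eqref{eq:sweep} and dominated
convergence, its upper limit as $t\to\infty$ is at most $J/2$, where $J$
is the quantity in parentheses in \eqref{eq:lower}. Relative entropy does
not increase under measurable maps, and it is jointly lower semicontinuous
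under weak convergence. Hence the relative entropy of $\cN(0,\sigma^2)$
with respect to $\cN(1,\sigma^2)$ is at most $J/2$. This forces $\sigma>0$
and $1/(2\sigma^2)\leq J/2$.
\end{proof}

\section{Proofs: Loss of memory via the study of two trajectories}
\label{sec:memory}

We now turn to Lemma \ref{lem:key}. The parameters are those of
\eqref{eq:param}.

\subsection{Cones of influence}

Consider the atoms that can reach, in the future or in the past, a
molecule of speed at most $U$:
\[
X^\pm:=\{(x,v)\in X\;:\;|x\pm sv|\leq1+Us\text{ for some }s\geq0\}.
\]
Let $\cF^\pm$ be the $\sigma$-algebra generated by $V$ and
$\omega\cap X^\pm$. Let $\cA$ be the event that $|Q(s)|\leq U|s|$ for all
$s\in\bR$, so that $\bP(\cA^c)\leq Cp$.

\begin{lemma}\label{lem:cones}
The following hold.
\begin{enumerate}[(a)]
\item A function of $(V(s))_{0\leq s\leq t}$ which vanishes unless
$|Q(s)|\leq Us$ on $[0,t]$ is $\cF^+$-measurable. The analogous statement
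holds for $[-t,0]$ and $\cF^-$.
\item Let $Y$ be $\cF^-$-measurable, $|Y|\leq1$, and let $s\geq0$. Then
$Y\circ\Phi_{-s}$ agrees on $\cA$ with an $\cF^-$-measurable function
bounded by one.
\end{enumerate}
\end{lemma}

\begin{proof}
An atom outside $X^+$ cannot touch a molecule with $|Q(s)|\leq Us$. By
(i), $z$ has a motion on $[0,t]$ obeying this bound if and only if
$(V,\omega\cap X^+)$ has one, and then the trajectories coincide. The same
holds in the past. This proves (a).

For (b), multiply $Y\circ\Phi_{-s}$ by the indicator of the event that
$|Q(-u)|\leq Uu$ for $u\in[0,s]$. This event belongs to $\cF^-$. On it,
$(V,\omega\cap X^-)$ determines the motion on $[-s,0]$ of the molecule and
of the atoms of $\omega\cap X^-$. Any other atom $(x,v)$ moves freely, and
in the state $\Phi_{-s}z$ it is the point $(x-sv-Q(-s),v)$. This point is
still outside $X^-$, because for $u\geq0$
\[
|x-sv-Q(-s)-uv|>1+U(s+u)-Us=1+Uu.
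\]
So these other atoms do not affect $Y\circ\Phi_{-s}$.
\end{proof}

For a bounded function $W$ of the state define
\[
\|W\|_-:=\bE\big|\bE(W\,|\,\cF^-)\big|,\qquad
RW(V,\omega):=\int W(V',\omega)\,\gamma_M(V')\,dV'.
\]
Thus $\|W\|_-$ is the supremum of $\bE(YW)$ over the $\cF^-$-measurable
$Y$ with $|Y|\leq1$, and $R$ resamples the velocity of the molecule. The
operator $R$ is an orthogonal projection in $L^2(\bP)$. It commutes with
$\bE(\,\cdot\,|\,\cF^-)$, since the two operators integrate out different
independent variables. This and Lemma \ref{lem:cones}(b) give
\begin{equation}\label{eq:contract}
\|RW\|_-\leq\|W\|_-,\qquad
\|W\circ\Phi_s\|_-\leq\|W\|_-+Cp\,|W|_\infty\quad(s\geq0).
\end{equation}

\subsection{Resampling the velocity}

The next lemma says that a function of the future which is almost
invariant under the flow is, when seen from the past, almost invariant
under resampling.

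\begin{lemma}\label{lem:resample}
If $H$ is $\cF^+$-measurable and $|H|\leq1$, then
\[
\|RH-H\|_-\leq CT^{\kappa/2}(\eta(H)+p)^{1/4}.
\]
\end{lemma}

\begin{proof}
Write $\ve:=(\eta(H)+p)^{1/2}$ and $h:=\bE(H\,|\,\cF^-)$. The atoms in
$X^+\setminus X^-$ are independent of $\cF^-$. We can therefore fix a
version of $h$, with $|h|\leq1$, which depends only on $V$ and
$\omega\cap X^+\cap X^-$.

First we show that $h$ is almost invariant under the flow. Let
$0\leq s\leq1$. Since $\|h-H\|_-=0$, \eqref{eq:contract} gives
$|\bE[h\cdot(h-H)\circ\Phi_s]|\leq Cp$. Hence
\[
\bE[h\cdot h\circ\Phi_s]\geq\bE[hH]-\eta(H)-Cp=\bE h^2-\eta(H)-Cp.
\]
By the invariance of $\bP$ it follows that
\begin{equation}\label{eq:almost}
\|h\circ\Phi_s-h\|_{L^2}\leq C\ve\qquad(|s|\leq1).
\end{equation}

Next we deduce that $h$ is almost invariant under a fast collision. Let
$N$ be the number of fast collisions in $(0,1)$. Their intensity is
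bounded, so $\bE N^2\leq C$. By \eqref{eq:almost} and \eqref{eq:palm},
\begin{equation}\label{eq:count}
\begin{split}
C\ve&\geq\bE\big[N\,|h\circ\Phi_1-h|\big]\\
&=\bE\int_0^{1\wedge\zeta}\!ds\int\pi_{V(s)}(dn\,dv)\,
\big|h(\Phi_1(z+a))-h(z+a)\big|,
\end{split}
\end{equation}
where $a=(x,v)=(Q(s)+n-sv,v)$. We claim that $h$ sees the added atom
neither at time $0$ nor at time $1$. By \eqref{eq:normal}, for $u\geq0$,
\[
n\cdot(x-uv)>-Us+1+U(s+u)=1+Uu.
\]
So $a\notin X^-$, and $h(z+a)=h(z)$.

Now let $z'$ be the state obtained from $\Phi_sz$ by changing the velocity
of the molecule to $V'$, and let $Q'$ be its trajectory. Suppose that
$z'\in\cA$. Since $v'\cdot n>U$, the outgoing atom never touches the
molecule again. Thus $\Phi_1(z+a)=\Phi_{1-s}z'+(x',v')$, where
$x'=n+(1-s)v'-Q'(1-s)$. For $u\geq 0$ we have $n\cdot(x'+uv')>1+Uu$. So
$(x',v')\notin X^+$, and $h(\Phi_1(z+a))=h(\Phi_{1-s}z')$.

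Consider, on the pairs of states $y=(V,\omega)$, $y'=(V',\omega)$, the
measure
\[
\Pi(dy\,dy'):=\bP(dy)\,k(V,V')\,dV'.
\]
By \eqref{eq:balance} both its marginals are bounded by $C\bP$. For each
$s$, make in \eqref{eq:count} the change of variables $y=\Phi_sz$,
$y'=z'$. The conditions $\zeta(\Phi_{-s}y)>s$ and $y'\in\cA$ fail on a set
of $\Pi$-measure at most $Cp$. Therefore
\[
\int_0^1ds\int\big|h(\Phi_{1-s}y')-h(\Phi_{-s}y)\big|\,\Pi(dy\,dy')
\leq C\ve.
\]
Using \eqref{eq:almost} and the bound on the marginals once more, we
obtain
\[
\bE\,\cE(h(\cdot,\omega))\leq\int|h(y')-h(y)|\,\Pi(dy\,dy')\leq C\ve.
\]
Finally we apply Lemma \ref{lem:gap} for each $\omega$. As
$\bP(V\notin B)\leq Cp$, this gives $\bE(Rh-h)^2\leq CT^\kappa\ve$. The
lemma follows, because $\|RH-H\|_-=\bE|Rh-h|$.
\end{proof}

\subsection{Inserting a stretch at rest}

Let $L\geq2$ be an integer, $\tau:=L^{-6}$ and $K:=L^7$, so that
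$K\tau=L$. Define the operators
\[
P_\pm W:=R(W\circ\Phi_{\pm\tau}).
\]
Their powers $P_\pm^K$ describe a forward and a backward evolution of
duration $L$, in which the velocity of the molecule is resampled every
$\tau$ units of time. The following estimate is proved in Section
\ref{sec:two}.

\begin{lemma}\label{lem:two}
If $G$ is a past functional and $H$ is a future functional, with
$|G|,|H|\leq1$, then
\[
\left|\bE\big[P_-^KG\cdot P_+^KH\big]-\bE G\,\bE H\right|\leq C/L.
\]
\end{lemma}

\begin{proof}[\bfseries Proof of Lemma \ref{lem:key}]
Multiply $G$ and $H$ by the indicators of the events that
$|Q(s)|\leq U|s|$ on their respective time intervals. This changes
$\Cov(G,H)$ and $\eta(H)$ by at most $Cp$. By Lemma \ref{lem:cones}(a) we
may thus assume that $G$ is $\cF^-$-measurable and $H$ is
$\cF^+$-measurable.

Write $DW:=W\circ\Phi_\tau$. Then $P_+=RD$, and the adjoint of $P_-$ in
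$L^2(\bP)$ is $DR$. Hence
\[
\bE\big[P_-^KG\cdot P_+^KH\big]=\bE\big[G\cdot(DR)^K(RD)^KH\big].
\]
Write $(DR)^K(RD)^K=O_1\cdots O_{4K}$, where each $O_j$ is $D$ or $R$.
Then
\[
O_1\cdots O_{4K}H-H=\sum_{j=1}^{4K}O_1\cdots O_{j-1}(O_jH-H).
\]
We have $\|DH-H\|_-\leq\eta(H)$, while $\|RH-H\|_-$ is bounded in Lemma
\ref{lem:resample}. Applying \eqref{eq:contract} repeatedly to each term,
we get
\[
\left|\bE\big[P_-^KG\cdot P_+^KH\big]-\bE[GH]\right|
\leq CKT^{\kappa/2}(\eta(H)+p)^{1/4}+CK^2p.
\]
Choose $L=\lceil T^{1/100}\rceil$, so that $KT^{\kappa/2}\leq CT^{8/100}$.
Since $p=T^{-9}$, Lemma \ref{lem:two} completes the proof.
\end{proof}

\section{Two trajectories estimates}\label{sec:two}

It remains to prove Lemma \ref{lem:two}. This is where we need $d\geq3$.

Let $V_j^\pm$, $1\leq j\leq K$, be independent vectors with density
$\gamma_M$, independent of the gas. The trajectory $Q^+(s)$, $s\geq0$,
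starts at the origin and follows the dynamics, except that its velocity is
reset to $V_j^+$ at time $(j-1)\tau$, for $j=1,\dots,K$. The trajectory
$Q^-(s)$, $s\leq0$, is built in the same way backward in time, with the
vectors $V_j^-$. Both resetting and the flow preserve $\bP$. Hence these
motions exist almost surely, and their velocity at each fixed time has
density $\gamma_M$.

Let $\hat H$ be the functional $H$ evaluated on the part of $Q^+$ after
time $L$, and let $\hat G$ be $G$ evaluated on the part of $Q^-$ before
time $-L$. We write $\bP^{\rm same}$ for the law in which the two
trajectories start from the same gas $\omega$, and $\bP^{\rm ind}$ for the
law in which they start from independent gases $\omega^+,\omega^-$. Then
\begin{equation}\label{eq:twolaws}
\bE^{\rm same}(\hat G\hat H)=\bE\big[P_-^KG\cdot P_+^KH\big],\qquad
\bE^{\rm ind}(\hat G\hat H)=\bE G\,\bE H.
\end{equation}

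Fix finite time intervals long enough to determine $\hat G$ and $\hat H$.
Let $\theta^\pm$, $S^\pm$, $\chi^\pm$, $\cK^\pm$ be the corresponding
objects of Section \ref{sec:met} (see Remark \ref{rem:reset}), with
$\theta^-\geq0$ measured backward in time. We say that there is a
\emph{close encounter} if $\chi^+\cap S^-\neq\emptyset$ or
$\chi^-\cap S^+\neq\emptyset$.

\begin{lemma}\label{lem:encounter}
Under $\bP^{\rm ind}$ the probability of a close encounter is at most
$C/L$.
\end{lemma}

Let us first see how this concludes the argument.

\begin{proof}[\bfseries Proof of Lemma \ref{lem:two}]
Condition on the vectors $V_j^\pm$. Then $\hat H$ and $S^+$ are functions
of $\chi^+$, while $\hat G$ and $S^-$ are functions of $\chi^-$. Call a
pair $\chi_1\in\cK^+$, $\chi_2\in\cK^-$ \emph{compatible} if
$\chi_1\cap S^-(\chi_2)=\chi_2\cap S^+(\chi_1)=\emptyset$.

Suppose that a compatible pair is contained in $\omega$, and that the rest
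of $\omega$ avoids $S^+(\chi_1)\cup S^-(\chi_2)$. Then, by (i),
$\chi^+(\omega)=\chi_1$ and $\chi^-(\omega)=\chi_2$. Applying
\eqref{eq:mecke} twice, we find that the law of $(\chi^+,\chi^-)$ under
$\bP^{\rm same}$ dominates the measure
\[
\Id_{\{\chi_1,\chi_2\text{ compatible}\}}\,
e^{-\lambda(S^+(\chi_1)\cup S^-(\chi_2))}\,
\hat\lambda(d\chi_1)\,\hat\lambda(d\chi_2).
\]
The exponential is at least
$e^{-\lambda(S^+(\chi_1))}e^{-\lambda(S^-(\chi_2))}$. So, by Lemma
\ref{lem:density}, the law under $\bP^{\rm same}$ dominates the
restriction to the compatible pairs of the law under $\bP^{\rm ind}$. Both
laws are probability measures. Integrating over the $V^\pm_j$ we obtain
\[
\big|\bE^{\rm same}(\hat G\hat H)-\bE^{\rm ind}(\hat G\hat H)\big|
\leq2\,\bP^{\rm ind}(\text{close encounter}).
\]
We conclude by \eqref{eq:twolaws} and Lemma \ref{lem:encounter}.
\end{proof}

\subsection{On the probability of a close encounter}

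\begin{proof}[\bfseries Proof of Lemma \ref{lem:encounter}]
We work under $\bP^{\rm ind}$. The two cases in the definition are treated
alike. We therefore bound the probability that some atom
$a=(x,v)\in\omega^+$ has both $\theta^+(a)$ and $\theta^-(a)$ finite.

\emph{Atoms with $\max\{\theta^+,\theta^-\}\leq L$.} Let $\Delta$ be the
largest value of $|Q^\pm(\pm s)|$ for $0\leq s\leq L$. On $[0,L]$, compare
$Q^+$ with the linear interpolation of the random walk with steps
$\tau V_j^+$. By Doob's inequality the expected maximum modulus of this
walk is at most $C\tau\sqrt K=C\sqrt{L\tau}$. The expected maximal
distance between the two paths is at most
\[
L\sup_{0\leq s\leq\tau}\bE|V(s)-V(0)|\leq CL\sqrt\tau,
\]
by \eqref{eq:first} and Cauchy--Schwarz. The same holds for $Q^-$. Hence
$\bE^{\rm ind}\Delta\leq CL^{-2}$ and
$\bP^{\rm ind}(\Delta>1/L)\leq C/L$.

If $\theta^\pm(a)\leq L$, then $x+\theta^+v$ and $x-\theta^-v$ both belong
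to the ball of radius $1+\Delta$ centered at the origin. By convexity so
does $x$. The probability that $\omega^+$ has an atom with
$1<|x|\leq1+1/L$ is at most $C/L$. So atoms of this first type exist with
probability at most $C/L$.

\emph{Atoms with $L<\max\{\theta^+,\theta^-\}<\infty$.} By
\eqref{eq:mecke} and (ii), their expected number is at most
\begin{equation}\label{eq:sum}
\sum_{i,j\geq0,\ i+j\geq L}\bE^{\rm ind}\lambda(S_{ij}),
\end{equation}
where $S_{ij}:=\{a\in X:\theta^+(a)\in[i,i+1],\ \theta^-(a)\in[j,j+1]\}$.
Let $\ell_{ij}$ be the sum of the lengths of $Q^+$ on $[i,i+1]$ and of
$Q^-$ on $[-j-1,-j]$. Suppose that $(x,v)\in S_{ij}$ and $q\leq|v|<q+1$,
with $q$ an integer. Setting $\beta:=2+q+\ell_{ij}$ we have
\[
|x+iv-Q^+(i)|\leq\beta,\qquad|x-jv-Q^-(-j)|\leq\beta.
\]
Subtracting, we see that $v$ is confined to a ball of radius
$2\beta/(i+j)$. Given $v$, the point $x$ is confined to a ball of radius
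$\beta$. Therefore
\[
\lambda(S_{ij})\leq C\sum_{q\geq0}e^{-q^2/2}\,
\frac{(2+q+\ell_{ij})^{2d}}{(i+j)^d}
\leq C\,\frac{(1+\ell_{ij})^{2d}}{(i+j)^d}.
\]
The velocities are Maxwellian at each time, so
$\bE^{\rm ind}(1+\ell_{ij})^{2d}\leq C$ by Jensen's inequality. Since
$d\geq3$, the sum \eqref{eq:sum} is at most
$C\sum_{l\geq L}l^{1-d}\leq C/L$.
\end{proof}

\end{document}
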